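\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{thma}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{Cor}{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\p{\mathbb{P}}
\def\fa{\mathcal{F}}
\def\G{\mathcal{G}}
\def\O{\mathcal{O}}
\def\U{\mathcal{U}}
\def\K{\overline{K}}
\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\h{\mathfrak{h}}
\def\Om{\Omega}
\def\te{\theta}
\def\be{\beta}
\def\pa{\partial}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
\title[Transverse structures of finite dimension]{Foliations with a transverse structure of finite dimension}
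\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the singular holomorphic foliations of arbitrary codimension on projective manifolds whose transverse structure is given by a linear algebraic group. Whatever the group and the poles, they are built from closed 1-forms, from globally nilpotent logarithmic connections, and from one pull-back over a base of dimension at most the codimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Basic definitions and results}\label{s:1}

Two classical constructions produce foliations of large dimension on a projective manifold. One can intersect the kernels of some closed rational 1-forms, for instance of logarithmic forms $\sum_j\lambda_j\,df_j/f_j$, or one can pull back a foliation from a variety of small dimension. Cerveau and Lins Neto studied both in arbitrary codimension in \cite{CL}, where they show that products of logarithmic 1-forms give irreducible components of the spaces of foliations of $\p^n$. The question behind such results is what else exists. In codimension one, their conjecture (see \cite{CLLPT}) predicts that a foliation which does not come from a surface is transversely projective. The transversely projective foliations were classified by Loray, Pereira and Touzet \cite[theorem D]{LPT}:

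\begin{thma}\label{t:11}
A transversely projective foliation of codimension one on a projective manifold is defined by a closed rational 1-form on a generically finite cover, or is the pull-back of a Riccati foliation over a curve, or is the pull-back of a tautological Riccati foliation over a polydisk Shimura orbifold.
\end{thma}

We will prove a structure theorem of this kind in every codimension and for every group. No assumption will be made on the singularities, on the pole divisor or on the order of the poles.

\medskip
{\bf Notation.} Let $X$ be a connected complex projective manifold and $\K$ an algebraic closure of $\C(X)$. A {\it cover} of $X$ is a generically finite morphism from another such manifold onto $X$. Every finite set of objects defined over $\K$ is rational on some cover. The letter $G$ denotes a connected linear algebraic group, $\g$ its Lie algebra and $\rk G$ the dimension of a maximal torus.

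A {\it flat form} is an element $\Om\in\g\otimes\Om^1_{\K}$ such that $d\Om+\frac12[\Om,\Om]=0$. The group $G(\K)$ acts on flat forms by gauge transformations. Each representation $W$ of $G$ gives an integrable connection $W_\Om=(W\otimes\K,\,d+\Om)$. We call $\Om$ {\it reduced} if, for every $W$, every subconnection of $W_\Om$ comes from a subrepresentation. This means that the differential Galois group over $\K$ is $G$. Any flat form becomes reduced after a gauge transformation, if $G$ is replaced by a suitable connected subgroup (cf. \cite{PS}).

\begin{definition}\label{d:1}
Let $G$ act faithfully on a smooth irreducible variety $Q$ of dimension $q$, and let $\Om$ be a flat form, rational on $X$. The {\it Riccati foliation} of $\Om$ is the foliation of $X\times Q$ by the graphs $x\mapsto g(x)\,y$, where $y\in Q$ and $g$ is a local solution of $dg=-\Om g$. A foliation $\fa$ of codimension $q$ has a {\it transverse structure of finite dimension} if, on some cover, it is the pull-back of such a Riccati foliation by a generically transverse rational section $x\mapsto(x,\sigma(x))$. We always take $\Om$ reduced, and call $G$ the group of the structure.
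\end{definition}

This includes the transversely affine and the transversely projective foliations. The foliation defined by a product $\te_1\wedge\dots\wedge\te_q$ of closed 1-forms corresponds to a group of translations of $Q=\C^q$. Note that $\rk G\le q$, because a faithful action of a torus is generically free.

We need an arithmetic notion. Write an integrable connection as $\nabla_i=\pa/\pa x_i+A_i$ in \'etale coordinates $x_1,\dots,x_n$. These data are defined over a finitely generated ring $A\subset\C$. At a closed point of $\operatorname{Spec}A$ of characteristic $p$, the operators $\psi_i=\nabla_i^{\,p}$ are matrices, called the $p$-curvatures.

\begin{definition}\label{d:2}
The connection is {\it globally nilpotent} if the $\psi_i$ are nilpotent at all closed points of a non-empty open subset of $\operatorname{Spec}A$.
\end{definition}

This property depends only on the connection over $\K$. By a theorem of Katz \cite[theorem 13.0]{K1}, it implies that the singularities are regular, with rational exponents. In other words, on a model with normal crossing poles, the connection has a logarithmic extension whose residues have rational eigenvalues \cite{D1}. Our main result is the following:

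\begin{thm}\label{t:1}
Let $\Om$ be a reduced flat form with group $G$. After passing to a cover of $X$ and making a gauge transformation, there are a connected normal subgroup $N\subset G$, with Lie algebra $\n$, and a dominant rational map $f\colon X\dashrightarrow S$ such that:
\begin{itemize}
\item[(a).] $\dim S\le\rk(G/N)$.
\item[(b).] The image of $\Om$ in $\g/\n$ is the pull-back by $f$ of a flat form on $S$.
\item[(c).] The adjoint connection $\n_\Om$ is globally nilpotent on $X$. In particular, it is logarithmic with rational exponents.
\end{itemize}
\end{thm}

The group $G$ need not be reductive and $\Om$ may have irregular poles. For foliations we obtain:

\begin{thm}\label{t:2}
Let $\fa$ be a foliation of codimension $q$ with a transverse structure of finite dimension, and let $N$ and $f$ be as in theorem \ref{t:1}. Then $\dim S\le q$ and:
\begin{itemize}
\item[(a).] If $N$ is trivial then, on a cover, $\fa$ is the pull-back of a Riccati foliation on the variety $S\times Q$, of dimension at most $2q$.
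\item[(b).] In general, the structure takes values in $N$ along the fibers of $f$. The radical $\mathfrak r$ of $\n$ is nilpotent, and the semisimple part $(\n/\mathfrak r)_\Om$ is globally nilpotent.
\end{itemize}
\end{thm}

Thus, along the fibers of $f$, the first integrals of $\fa$ are obtained from the solutions of a globally nilpotent system by algebraic operations, by integrations, and by exponentials of primitives of closed algebraic 1-forms. If $G$ is solvable, the structure is nilpotent along the fibers. Two other cases take the form of an alternative.

\begin{Cor}\label{c:1}
Assume that $\fa$ is transversely affine, that $G$ contains the translations of $\C^q$, and that its linear part is irreducible. Then, on a cover, one of the following holds:
\begin{itemize}
\item[(a).] $\fa$ is the pull-back of a Riccati foliation on $S\times\C^q$, with $\dim S\le q$.
\item[(b).] $\fa$ is defined by a closed rational $q$-form, and the linear part of its structure is globally nilpotent.
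\end{itemize}
\end{Cor}

\begin{Cor}\label{c:2}
Assume that $\g$ is simple. Then, on a cover, one of the following holds:
\begin{itemize}
\item[(a).] $\fa$ is the pull-back of a Riccati foliation on $S\times Q$, with $\dim S\le\rk G$.
\item[(b).] $\g_\Om$ is globally nilpotent, and its monodromy $\pi_1(U)\to\operatorname{Ad}G$ is rigid, for any Zariski open set $U\ne\emptyset$ on which $\Om$ has no poles.
\end{itemize}
\end{Cor}

Here rigid means that the conjugacy class is open in the variety of all representations; the local monodromies are not fixed. Hilbert modular foliations show that (b) cannot be omitted.

\begin{ex}\label{ex:11}
The bound in theorem \ref{t:1} is attained. Let $m\ge3$ be odd and
\[
P=\frac{x^{m+1}}{m+1}+t_{m-1}x^{m-1}+\dots+t_1x\,.
\]
The integrals $\int e^{P}dx$ satisfy a system of rank $m$ on $\C^{m-1}$. Its projective Galois group is $PGL_m$, already on the $t_1$-axis \cite[\S4.2]{K2}. We will see in \S\ref{ss:21} that its projectivization is not globally nilpotent and does not come from a variety of dimension less than $m-1=\rk PGL_m$.
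\end{ex}

Since the bound involves only the rank, the method also says something about foliations without any transverse structure. Let $Y$ be a smooth irreducible quasi-projective variety which is open in a leaf of a foliation of codimension $q$. The $k$-jets of the local first integrals vanishing on $Y$ form an integrable connection on $Y$, the $k$-th variational equation. Its Galois group $G_k$ over $\overline{\C(Y)}$ is a subgroup of the group $\Diff_k$ of $k$-jets of biholomorphisms of $(\C^q,0)$.

\begin{thm}\label{t:3}
There is a single dominant rational map from a cover of $Y$ to a variety $S$, with $\dim S\le q$, for which {\rm(b)} and {\rm(c)} of theorem \ref{t:1} hold for every variational equation, up to covers that may depend on $k$. If $G_k=\Diff_k$ for all $k$, then all the variational equations come from $S$, up to such covers.
\end{thm}

Theorem \ref{t:3} does not say that the foliation itself is a pull-back, and we do not answer the following question:

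\begin{prob}
Let $\fa$ be a foliation of codimension $q$ whose transverse Galois pseudogroup is primitive and of infinite dimension. Is $\fa$ the pull-back of a foliation on a variety of dimension at most $2q$?
\end{prob}

\begin{rem}
For subgroups of $PGL_2$ the factorization is due to Cousin and Pereira \cite{CP} and to Loray, Pereira and Touzet \cite{LPT}, who rely on \cite{CS}. They also identify the rigid case with Shimura varieties, which we do not attempt in higher rank. For representations of fundamental groups, that is, for regular singularities, factorization through dimension at most the rank goes back to Zuo \cite{Zu} and Jost and Zuo \cite{JZ} for simple groups; solvable groups are studied in \cite{AN} and \cite{Dz}. Nilpotence of the $p$-curvatures of rigid connections on projective manifolds is proved in \cite{EG}. The analogue of theorem \ref{t:3} for holonomy groups in codimension one is in \cite{CLPT}. What is new in theorem \ref{t:1} is that it covers all groups and irregular poles, with the sharp bound (a) and the arithmetic conclusion (c).

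The idea of building a fibration from spectral 1-forms comes from \cite{Zu} and \cite{JZ}, where the forms are given by Higgs fields and harmonic maps. Here they are given by the $p$-curvatures, and their closedness is a form of Bitoun's theorem \cite{Bi}. The use of the Hodge index theorem with a quotient of the Albanese variety follows \cite{To}.
\end{rem}

The proof goes as follows. Modulo $p$, the connection $\g_\Om$ has a horizontal projector onto the generalized kernel of its $p$-curvatures. The orders of its poles can grow with $p$ only along divisors on which a spectral form vanishes (\S\ref{s:2}). On the fibers of a suitable fibration such divisors cannot move (\S\ref{s:3}). The projector therefore has bounded degree on the fibers and lifts to characteristic zero, and this constrains the Galois group (\S\ref{s:4}).

\section{Spectral forms}\label{s:2}

\subsection{Preliminaries.}\label{ss:21}
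A {\it reduction datum} consists of a countable family $(k_s)$ of algebraic closures of finite fields, an ultrafilter $\U$ on the set of indices, and an isomorphism $\C\simeq\prod_sk_s/\U$. ``For almost all $s$'' and ``bounded'' refer to a set of indices belonging to $\U$. We write $p$ for the characteristic of $k_s$; it tends to infinity along $\U$.

Fix such a datum. If $A\subset\C$ is a finitely generated ring, its inclusion in $\C$ is induced by homomorphisms $A\to k_s$, defined and unique for almost all $s$. Hence varieties, divisors, forms and connections over $\C$ have reductions, denoted by an index $s$, which we omit when no confusion is possible. Smoothness, irreducibility, orders of poles, intersection numbers and algebraic identities are preserved for almost all $s$. Conversely, we have the following lifting principle:
\begin{itemize}
\item[(L).] If $D$ is a divisor on a projective manifold $Y$ and $u_s\in H^0(Y_s,\O(D_s))$, then there is $u\in H^0(Y,\O(D))$ whose reduction is $u_s$ for almost all $s$.
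\end{itemize}
Indeed, a basis of $H^0(Y,\O(D))$ reduces to a basis for almost all $s$, and the coordinates of the $u_s$ define complex numbers.

In characteristic $p$, the $p$-curvature $\psi(v)=\nabla_v^p-\nabla_{v^p}$ is additive in the vector field $v$ and satisfies $\psi(av)=a^p\psi(v)$. The endomorphisms $\psi(v)$ are horizontal and commute with each other \cite[\S5]{K1}.

\begin{lemma}\label{l:21}
Let $M$ be an integrable connection of rank $m$ over $\K$. There are $\te_1,\dots,\te_m\in\Om^1_{\K}$, unique up to order, such that for almost all $s$ the joint eigenvalues of the $\psi(v)$ are the functions $v\mapsto\te_j(v)^p$.
\end{lemma}

{\it Proof.}
We may assume that $M$ is rational on $X$. Choose a divisor $D$ such that on $X\setminus D$ there are \'etale coordinates and $\nabla_i=\pa_i+A_i$ has no poles. Each application of $\nabla_i$ raises the order of a pole along $D$ by a bounded amount. Therefore $\psi_i=\nabla_i^p$ has poles of order $O(p)$.

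Since $\psi_i$ is horizontal, the coefficients of its characteristic polynomial are killed by all the $\pa_j$, and so they are $p$-th powers:
\[
\det(T-\psi_i)=T^m+c_{i1}^{\,p}\,T^{m-1}+\dots+c_{im}^{\,p}\,.
\]
The $c_{il}$ have bounded poles, so they lift to $\C(X)$ by (L). Pass to a cover on which the polynomials $T^m+c_{i1}T^{m-1}+\dots+c_{im}$ split. Every joint eigenvalue of $(\psi_1,\dots,\psi_n)$ is then of the form $(a_1^p,\dots,a_n^p)$, where $a_i$ is a root of the $i$-th polynomial. There are finitely many possible lists of such tuples, so one list occurs for almost all $s$. The corresponding forms $\sum_ia_i\,dx_i$ are the $\te_j$. Uniqueness is clear.
\qed

\medskip
We call the $\te_j$ the {\it spectral forms} of $M$. They are gauge invariant. Those of an extension are those of the subconnection together with those of the quotient.

\begin{rem}\label{r:21}
If $M$ is not globally nilpotent, then it has a non-zero spectral form for some reduction datum. In fact, the set $\Sigma$ of closed points of $\operatorname{Spec}A$ at which some $\psi_i$ is not nilpotent is countable and Zariski dense. Let $\U$ be an ultrafilter on $\Sigma$ containing the trace of every non-empty open set, and let $k_s$ be the algebraic closure of the residue field at $s$. Then $A$ embeds in $\prod k_s/\U$, which is an algebraically closed field with the cardinality of the continuum. This field is isomorphic to $\C$ over $A$.
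\end{rem}

The connection of example \ref{ex:11} is the cokernel of $\pa_x+P'$ on $\C[t][x]$, where $P'=\pa P/\pa x$, with $\nabla_j=\pa_{t_j}+x^j$. Here $\psi_j$ is the multiplication by $x^{jp}$, and $(\pa_x+P')^p=(P')^p$ acts as zero. As $P'$ is irreducible of degree $m$, the spectral forms are $\te_i=\sum_jx_i^{\,j}\,dt_j$, where $x_1,\dots,x_m$ are the roots of $P'$. The non-zero spectral forms of the adjoint connection are the differences $\te_i-\te_l$. By Vandermonde's determinant they span the cotangent space, which proves the assertions of the example.

\medskip
Let $K_0$ be an algebraically closed field with $\C\subset K_0\subset\K$. A derivation of $\K$ is {\it $K_0$-vertical} if it vanishes on $K_0$.

\begin{lemma}\label{l:22}
Let $H\subset GL_m$ be an algebraic group with Lie algebra $\h$. Assume that the connection matrix of $M$ takes values in $\h\otimes\K$ on the $K_0$-vertical derivations. Then the images of the spectral forms in $\Om^1_{\K/K_0}$ span a $\Q$-vector space of dimension at most $\rk H$.
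\end{lemma}

{\it Proof.}
Choose the coordinates so that $x_{e+1},\dots,x_n$ is a transcendence basis of $K_0$. For $i\le e$, Jacobson's formula expresses $\psi_i=(\pa_i+A_i)^p$ as the sum of $A_i^p$ and of a Lie polynomial in $A_i$ and its derivatives. The Lie algebra of an algebraic group is closed under $p$-th powers, so $\psi_i$ has values in $\h_s$.

Let $\mathbb K$ be the ultraproduct of the fields $\overline{k_s(X_s)}$. It is algebraically closed and contains $\C$. The matrices $\psi_1,\dots,\psi_e$ define commuting elements of $\h\otimes\mathbb K$, which lie in a Borel subalgebra. Consequently their joint eigenvalues, suitably ordered, satisfy all the integral linear relations satisfied by the $m$ weights of a maximal torus of $H$. These relations are generated by finitely many of them, and extraction of $p$-th roots is additive. Hence the tuples $(\te_j(\pa_1),\dots,\te_j(\pa_e))$ satisfy the same relations.
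\qed

\subsection{Normal form along a divisor.}\label{ss:22}
Assume that $M$ and its spectral forms are rational on $X$. Let $\pi_s$ be the projector onto the common generalized kernel of the $\psi(v)$, along the other joint generalized eigenspaces. For each non-zero spectral form $\te$ choose a vector field $v_\te$ with $\te(v_\te)\neq0$. Then
\begin{equation}\label{eq:1}
\pi_s=\prod_{\te\ne0}\Big(1-\te(v_\te)^{-pm}\,\psi(v_\te)^m\Big)^m\,.
\end{equation}
Indeed, every factor is the identity on the generalized kernel, and the factor of index $\te$ vanishes on the generalized eigenspace of $\te$. In particular, $\pi_s$ is horizontal.

\begin{definition}
Let $\be\ne0$ be a rational 1-form. A prime divisor $E$ is a {\it wall} of $\be$ if it is not a pole of $\be$ and the pull-back $\be|_E$ is zero.
\end{definition}

If $x$ is an equation of $E$ at its generic point, this means that $\be\in x\,\Om^1(\log E)$.

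\begin{lemma}\label{l:23}
In the above situation:
\begin{itemize}
\item[(a).] The spectral forms are closed.
\item[(b).] If $E$ is not a wall of any non-zero spectral form, then the entries of $\pi_s$ have poles of bounded order along $E_s$.
\end{itemize}
\end{lemma}

{\it Proof.}
Let $E$ be any prime divisor. We work at its generic point, with coordinates $x,y_2,\dots,y_n$ such that $E=(x=0)$, and we set $\delta=x\,\pa_x$. We may replace $E$ by a divisor that dominates it on a cover, because a basis of logarithmic forms pulls back to a basis of logarithmic forms.

We use the Levelt--Turrittin theorem at the generic point of a divisor (cf. \cite[\S3]{Ma}): after a finite extension, the completion of an integrable connection is a direct sum of connections $d+d\phi_j+(\text{logarithmic matrix})$. Approximating the $\phi_j$ and the basis to a high order, we get a {\it rational} basis in which
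\begin{equation}\label{eq:2}
\nabla=d+d\Phi+A\,,\qquad \Phi=\operatorname{diag}(\phi_1I,\dots,\phi_lI)\,.
\end{equation}
Here $A$ is logarithmic along $E$, the $\phi_j$ are rational, each of them is zero or has a pole, and $\phi_i-\phi_j$ has a pole of order $m_{ij}\ge1$ for $i\ne j$. This change of basis does not depend on $s$, so it does not affect (b).

\begin{claim}\label{cl:21}
For almost all $s$, a change of basis invertible over the completed local ring $\widehat\O$ of $E_s$ puts the reduction of \eqref{eq:2} in the same form, with $A$ block diagonal.
\end{claim}

{\it Proof.}
Write $\nabla_\delta=\delta+\Lambda+B$, where $\Lambda=\delta\Phi$ and $B$ has entries in $\widehat\O$. We look for $Z$ with zero diagonal blocks and $B'$ block diagonal such that
$\nabla_\delta\circ(1+Z)=(1+Z)\circ(\delta+\Lambda+B')$. This is equivalent to
\[
B'=(B+BZ)_{\rm diag}\,,\qquad [\Lambda,Z]=ZB'-\delta Z-(B+BZ)_{\rm off}\,.
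\]
If $p>m_{ij}$, then $\delta(\phi_i-\phi_j)$ has a pole of order $m_{ij}$. Thus the inverse of $\ad\Lambda$ multiplies the block $(i,j)$ by an element of $x^{m_{ij}}\widehat\O$, and successive approximation gives a solution with $Z_{ij}$ divisible by $x^{m_{ij}}$. The new connection matrix is
\[
d\Phi+(1+Z)^{-1}\big([d\Phi,Z]+A(1+Z)+dZ\big)\,,
\]
and its second term is logarithmic. If $C$ is the new matrix of some $\nabla_{\pa/\pa y_k}$, integrability gives
\[
\delta(\phi_i-\phi_j)\,C_{ij}=-\delta C_{ij}-B'_iC_{ij}+C_{ij}B'_j\,,\qquad i\ne j\,.
\]
Comparing the orders of the two sides we get $C_{ij}=0$.
\qed

\medskip
Let $v$ be one of the fields $\delta,\pa/\pa y_2,\dots,\pa/\pa y_n$, so that $v^p$ is $v$ or $0$. On the $j$-th block, $\psi(v)$ is the sum of $(v\phi_j)^p$ and of a matrix with entries in $\widehat\O$. Hence the spectral forms of this block can be written as $\te=d\phi_j+\gamma$, with $\gamma$ logarithmic along $E$.

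In particular, $d\te$ is logarithmic along every prime divisor. On a model where the poles of $\te$ lie in a normal crossing divisor $D$, it is a global logarithmic 2-form which is exact on $X\setminus D$. By Deligne's theorem, $H^0(X,\Om^2(\log D))$ injects into $H^2(X\setminus D,\C)$ \cite[\S3.2]{D2}. This proves (a).

Let us prove (b). If $\phi_j\ne0$, no spectral form of the $j$-th block is zero, and $\pi_s$ vanishes on this block. On the block with $\phi_j=0$, the matrices $\psi(v)$ have entries in $\widehat\O$ and the spectral forms are logarithmic. Since $E$ is not a wall, for each non-zero one we can choose $v_\te$ among the above fields so that $\te(v_\te)$ is a unit. Formula \eqref{eq:1}, applied to this block, shows that $\pi_s$ has entries in $\widehat\O$.
\qed

\section{Walls of closed 1-forms}\label{s:3}

This section takes place over $\C$. In \S\ref{ss:31} we replace closed forms with arbitrary poles by simpler ones, and in \S\ref{ss:32} we prove that the walls of holomorphic forms do not move.

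\subsection{Elementary forms.}\label{ss:31}
A 1-form on $X$ is {\it elementary} if it is holomorphic, or of the form $dh$ or $c\,dh/h$, with $h\in\C(X)^*$ and $c\in\Q$.

\begin{lemma}\label{l:31}
Let $L$ be a finite dimensional $\Q$-vector space of closed rational 1-forms on $X$. One can associate to each non-zero $\be\in L$ a non-zero elementary form $\be^\flat$ in such a way that:
\begin{itemize}
\item[(a).] Let $X'\to X$ be a birational morphism of projective manifolds and $Z\subset X'$ an irreducible subvariety. If $Z$ is not contained in the poles of $\be$ and $\be|_Z=0$, then the same is true for $\be^\flat$.
\item[(b).] For a subspace $L'\subset L$, let $V(L')$ be the $\C$-span of the forms $\be^\flat$, $\be\in L'\setminus\{0\}$. Then $\dim_\C V(L)/V(L')\le\dim_\Q L/L'$.
\end{itemize}
\end{lemma}

{\it Proof.}
We will construct a filtration $L=L_0\supset L_1\supset\dots\supset L_t=0$ and $\Q$-linear maps $b_j$, defined on $L_{j-1}$ and with kernel $L_j$, such that $b_j(\be)$ is elementary and has property (a). Then we set $\be^\flat=b_j(\be)$ for $\be\in L_{j-1}\setminus L_j$. Assertion (b) follows, because the codimensions of $b_j(L'\cap L_{j-1})$ in $b_j(L_{j-1})$ add up to $\dim L/L'$. Below, $\widetilde Z$ is a desingularization of a subvariety as in (a), on which $\be$ vanishes.

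{\it $1^{st}$ step.} Let $\mu_1,\dots,\mu_e$ be a basis of the $\Q$-span of the residues of the forms of $L$. The residue divisor of $\be$ is $\sum_k\mu_kD_k(\be)$, where the $D_k(\be)$ are $\Q$-divisors supported on the poles of $\be$. Locally $\be=\sum\lambda_i\,dg_i/g_i+dg$, with $g$ meromorphic (cf. \cite{CM}), so the $D_k(\be)$ commute with pull-back. In particular, their pull-backs to $\widetilde Z$ are zero. The residue divisor has zero class in $H^2(X,\C)$, and therefore so has each $D_k(\be)$. We obtain linear maps $c_k\colon L\to\Pic^0(X)\otimes\Q$.

Let $z_1,\dots,z_l\in\Pic^0(X)$ represent a basis of $\sum_kc_k(L)$. Let $B\subset\Pic^0(X)^l$ be the identity component of the Zariski closure of the group generated by $(z_1,\dots,z_l)$. Choose a very general vector $(\xi_1,\dots,\xi_l)$ in the Lie algebra of $B$, and define a $\Q$-linear map $\xi$, with values in $H^1(X,\O)$, by $\xi(z_i)=\xi_i$. Let $z=\sum n_iz_i$, with integers $n_i$ not all zero. The homomorphism $\sum n_i\,{\rm pr}_i$ maps $B$ onto the identity component $B_z\neq0$ of the closure of the group generated by $z$. Hence $\xi(z)$ is a non-zero vector tangent to $B_z$. So $\xi$ is injective, and $\xi(z)$ pulls back to zero on $\widetilde Z$ whenever $z$ pulls back to a torsion point.

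For $1\le k\le e$, let $b_k(\be)$ be the holomorphic 1-form conjugate to $\xi(c_k(\be))$. It has property (a), and $L_e=\bigcap_k\ker c_k$.

{\it $2^{nd}$ step.} For $\be\in L_e$, the divisor $D_k(\be)$ is the divisor of a unique element $h_k\in(\C(X)^*/\C^*)\otimes\Q$. The form $\be'=\be-\sum_k\mu_k\,dh_k/h_k$ has local meromorphic primitives. Hence it has a class in $H^1(X,\C)$, which we write as $\alpha'+\overline{\alpha''}$, with $\alpha'$ and $\alpha''$ holomorphic. On $\widetilde Z$ the $h_k$ have no zeros or poles, so they are constant. It follows that $\be'$, $\alpha'$ and $\alpha''$ vanish on $\widetilde Z$. We take as the next maps, in this order,
\[
\be\mapsto\alpha'\,,\quad\be\mapsto\alpha''\,,\quad\be\mapsto dh_1/h_1\,,\ \dots\,,\quad\be\mapsto dh_e/h_e\,.
\]

{\it $3^{rd}$ step.} A form killed by all the preceding maps is the differential of a rational function. We take the identity as the last map.
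\qed

\subsection{A consequence of the Hodge index theorem.}\label{ss:32}

\begin{lemma}\label{l:32}
Let $F$ be a projective manifold of dimension $d\ge1$ and $V$ a space of holomorphic 1-forms on $F$. Assume that the foliation $\ker V$ has no non-constant rational first integral. Let $R$ be an effective real divisor such that every component $E$ of $R$ is smooth, is a wall of some non-zero form of $V$, and satisfies that the class $R|_E$ is pseudoeffective. Then $R=0$.
\end{lemma}

{\it Proof.}
Suppose that $R\ne0$. By the {\it rank} of a subvariety we mean the generic rank of the pull-back of $V$ to it. The rank $\rho$ of $F$ is at most $d-1$, by the hypothesis. Let $k$ be the largest rank of a component of $R$. Fix a component $E$ of rank $k$ and a non-zero $\be\in V$ with $\be|_E=0$.

We will use twice the following observation. Let $Z$ be a subvariety of a connected submanifold $Z'$ of $F$, both of rank $k$. If $\be|_Z=0$ then $\be|_{Z'}=0$. Indeed, near a general point of $Z$ there are primitives $y_1,\dots,y_k$ of forms of $V$ that define a submersion on $Z$, and so on $Z'$. A primitive of $\be|_{Z'}$ is a function of $y_1,\dots,y_k$ which is constant on $Z$, hence constant.

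Taking $Z=E$ and $Z'=F$, we get $k+1\le\rho\le d-1$. Let $\kappa$ be a K\"ahler form and $\eta=i\sum_j\alpha_j\wedge\overline{\alpha_j}$, where $(\alpha_j)$ is a basis of $V$. On real $(1,1)$-classes consider the symmetric form
\[
\langle u,w\rangle=\int_Fu\wedge w\wedge\eta^k\wedge\kappa^{d-k-2}\,.
\]
If $\eta$ is replaced by the K\"ahler form $\eta+\epsilon\kappa$, this form has exactly one positive eigenvalue, by the mixed Hodge--Riemann relations \cite{DN}. Letting $\epsilon\to0$, we see that $\langle\ ,\ \rangle$ has at most one.

Write $R=R_0+R_1$, where $R_0$ collects the components of rank $k$ on which $\be$ vanishes. We assert that $\langle R_0,R_1\rangle=0$. Otherwise there are components $E_0$ of $R_0$ and $E_1$ of $R_1$ such that $E_0\cap E_1$ has a component $Z$ of rank $k$. Then $E_1$ has rank $k$, and the observation gives $\be|_{E_1}=0$, a contradiction. Therefore
\[
\langle R_0,R_0\rangle=\langle R_0,R\rangle\ge0\,,
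\]
by the hypothesis of pseudoeffectivity. By the definition of $k$ we also have $\langle R_0,\kappa\rangle>0$ and $\langle R_0,\eta\rangle=0$.

Let $B$ be the abelian subvariety of $\operatorname{Alb}(F)$ generated by the images of the Albanese varieties of the components of $R_0$. Since $\be$ vanishes on $B$, the map $a\colon F\to\operatorname{Alb}(F)/B$ is not constant. It is constant on each component of $R_0$. Thus, if $\zeta$ is the pull-back by $a$ of a K\"ahler form, the class $w=\zeta+\eta$ is orthogonal to $R_0$.

If we had $\langle w,w\rangle>0$, the form would be negative semidefinite on $w^\perp$. Then $R_0$ would be orthogonal to all of $w^\perp$, and so to every class, contrary to $\langle R_0,\kappa\rangle>0$. Hence $\langle w,w\rangle\le0$. As all the forms involved are semipositive, this gives
\[
\zeta\wedge\eta^{k+1}\wedge\kappa^{d-k-2}\equiv0\,.
\]
At a point where $\eta$ has rank $\rho\ge k+1$, this identity forces $\zeta$ to vanish on $\ker\eta$, as one sees by diagonalizing $\eta$ and $\kappa$. So $a$ is constant on the leaves of $\ker V$, which contradicts the hypothesis.
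\qed

\section{Proof of theorem \ref{t:1}}\label{s:4}

\subsection{The Galois group along a fibration.}\label{ss:41}
Let $\Om$ be reduced with group $G$, and let $K_0$ be an algebraically closed field with $\C\subset K_0\subset\K$. On a suitable cover there is a morphism $f\colon X\to S$ with connected fibers such that $K_0=\overline{\C(S)}$. For a representation $W$, let $W^\natural\subset W\otimes\K$ be the $K_0$-space of the vectors killed by $\nabla_v$ for all $K_0$-vertical $v$.

\begin{lemma}\label{l:41}
There is a connected normal subgroup $N=N(K_0)$ of $G$ such that:
\begin{itemize}
\item[(a).] For every $W$, the $\K$-span of $W^\natural$ is $W^N\otimes\K$.
\item[(b).] After a gauge transformation, the image of $\Om$ in $\g/\n$ has coefficients in $\Om^1_{K_0}$. In particular, $\Om$ takes values in $\n\otimes\K$ on vertical derivations.
\end{itemize}
Moreover, $N(\C)=G$, and $N(K_1)\subset N(K_0)$ if $K_0\subset K_1$.
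\end{lemma}

{\it Proof.}
The map $W^\natural\otimes_{K_0}\K\to W\otimes\K$ is injective. Its image is a subconnection, because extensions of derivations of $K_0$ normalize the vertical ones. So the image is $W'\otimes\K$ for a subrepresentation $W'$. The representations with $W'=W$ are stable under sums, tensor products, duals and subquotients. Hence they are the representations of a quotient $G/N$. For any $W$, both $W'$ and $W^N$ belong to this class, and (a) follows.

On the representations of $G/N$, the functor $W\mapsto W^\natural$ is a fiber functor over $K_0$. Since $K_0$ is algebraically closed, it is isomorphic to $W\mapsto W\otimes K_0$. This gives $g\in(G/N)(\K)$ such that $W^\natural=g\,(W\otimes K_0)$ for all these $W$. Use a lift of $g$ to $G(\K)$ as gauge transformation. The image of the new form in $\g/\n$ vanishes on vertical derivations, and flatness then shows that its coefficients lie in $\Om^1_{K_0}$. This proves (b).

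By (b), the representations of $G/N^0$ satisfy $W'=W$, so $N=N^0$. The last assertions follow from the definition.
\qed

\begin{rem}\label{r:41}
Let $k_0\subset\C$ be a countable algebraically closed field over which all the objects under consideration are defined. A {\it very general fiber} $F$ of $f$ is a fiber over a point that is generic over $k_0$. It is obtained from the geometric generic fiber over $k_0$ by an extension of constants. Rational horizontal sections and rational first integrals commute with such extensions. Therefore:
\begin{itemize}
\item[(i).] A rational horizontal section of $W_\Om|_F$ takes values in $W^N$.
\item[(ii).] If $K_0$ is the field of first integrals in $\K$ of a foliation $\G$, then $\G|_F$ has no non-constant rational first integral.
\end{itemize}
\end{rem}

\subsection{The induction step.}\label{ss:42}

\begin{lemma}\label{l:42}
Let $N=N(K_0)$ and assume that $\n_\Om$ is not globally nilpotent. Then there is an algebraically closed field $K_1$, with $K_0\subset K_1\subset\K$, such that $N_1=N(K_1)$ satisfies
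\[
\dim N_1<\dim N\qquad\text{and}\qquad\trdeg(K_1/K_0)\le\rk(N/N_1)\,.
\]
\end{lemma}

Let us see first how this implies theorem \ref{t:1}. Start with $K_0=\C$ and $N=G$, and apply the lemma as long as possible. The rank is additive in exact sequences, so the inequality $\trdeg K_0\le\rk(G/N)$ is preserved. The process stops because $\dim N$ decreases. At the end we have (a) and (c), and lemma \ref{l:41} gives (b).

\medskip
{\it Proof of lemma \ref{l:42}.}
By remark \ref{r:21}, we can fix a reduction datum for which $\n_\Om$ has a non-zero spectral form. Pass to a cover on which $\Om$, the spectral forms of $\g_\Om$ and a transcendence basis of $K_0$ are rational. Let $L$ be the $\Q$-span of the spectral forms of $\g_\Om$. They are closed by lemma \ref{l:23}, so lemma \ref{l:31} applies; set $V=V(L)$.

Let $\G$ be the foliation defined by the forms of $V$ and the differentials of the elements of $K_0$. We define $K_1$ as its field of first integrals in $\K$. This field is algebraically closed. It is algebraic over $K_1\cap\C(X)$, because the minimal polynomial of an algebraic first integral has first integrals as coefficients. After a birational modification we may assume that:
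\begin{itemize}
\item $K_1\cap\C(X)=\C(S_1)$ for a morphism $f_1\colon X\to S_1$ with connected fibers;
\item there is a simple normal crossing divisor $D$ such that $U=X\setminus D$ has \'etale coordinates, $\Om$ and the spectral forms have no poles on $U$, and each non-zero spectral form has a coefficient that is invertible on $U$.
\end{itemize}
By \eqref{eq:1}, the projector $\pi_s$ of $\g_\Om$ has no poles on $U_s$.

Our first goal is to prove that all spectral forms of $(\n_1)_\Om$ are zero. If $K_1=\K$ then $\n_1=0$ and there is nothing to prove. Otherwise, let $F$ be a very general fiber of $f_1$. It is smooth and $D|_F$ has simple normal crossings. If a form $\be^\flat$ is of type $dh$ or $c\,dh/h$, then $h\in K_1$ and $\be^\flat|_F=0$. Hence $V_F=V|_F$ consists of holomorphic forms. By remark \ref{r:41}, the foliation $\ker V_F=\G|_F$ has no non-constant rational first integral.

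\begin{claim}\label{cl:41}
Let $E$ be a component of $D$ that is a wall of a non-zero spectral form $\te$. Then every component of $E\cap F$ is a wall of a non-zero form of $V_F$.
\end{claim}

{\it Proof.}
If $E$ meets $F$ then $E$ dominates $S_1$. By lemma \ref{l:31} we have $\te^\flat|_E=0$, so it suffices to show that $\te^\flat|_F\ne0$. If not, the closed form $\te^\flat$ vanishes on the fibers of $f_1$, and so it is the pull-back of a non-zero form on $S_1$. Such a form cannot vanish on a divisor that dominates $S_1$.
\qed

\begin{claim}\label{cl:42}
The restrictions $\pi_s|_{F_s}$ are the reductions of a rational horizontal section $\pi$ of $\End(\g)_\Om|_F$.
\end{claim}

{\it Proof.}
Let $P_s=\sum_Em_{E,s}\,E_s$ be the smallest effective divisor on $F_s$ that bounds the poles of all entries of $\pi_s|_{F_s}$. Here $E$ runs over the components of $D|_F$. By (L), it is enough to prove that $m_s=\max_Em_{E,s}$ is bounded. Suppose that it is not, and set
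\[
R=\sum_E\Big(\lim_{\U}\frac{m_{E,s}}{m_s}\Big)\,E\,.
\]
This is a non-zero effective real divisor on the complex manifold $F$. If $E$ is a component of $R$, then $m_{E,s}$ is unbounded. By lemma \ref{l:23}, the component of $D$ containing $E$ is a wall of a non-zero spectral form. By claim \ref{cl:41}, $E$ is a wall of a non-zero form of $V_F$. In particular $V_F\neq0$, and so $\dim F\ge2$.

Some entry $u_s$ of $\pi_s|_{F_s}$ has a pole of order exactly $m_{E,s}$ along $E_s$. The divisor $P_s+\operatorname{div}(u_s)$ is effective and does not contain $E_s$. Thus $P_s|_{E_s}$ is linearly equivalent to an effective divisor. Let $C$ be a strongly movable curve of $E$, that is, the image of a complete intersection of very ample divisors on a modification of $E$. Its reduction is of the same type, so $P_s\cdot C_s\ge0$ for almost all $s$. Dividing by $m_s$ we get $R\cdot C\ge0$. The pseudoeffective cone is dual to the cone generated by the strongly movable curves \cite[theorem 2.2]{BDPP}, so $R|_E$ is pseudoeffective. This contradicts lemma \ref{l:32}.
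\qed

\begin{claim}\label{cl:43}
All spectral forms of $(\n_1)_\Om$ are zero.
\end{claim}

{\it Proof.}
By remark \ref{r:41}, the section $\pi$ takes values in $\End(\g)^{N_1}$. So it commutes with $\ad y$ for every $y\in\n_1$, and the same is true of its reductions.

Fix a point $z\in F_s\cap U_s$, and let $\g_0\subset\g_s$ be the image of $\pi_s(z)$. It is the common generalized kernel of the $\psi_i(z)$. We have $\psi_i=\ad\Psi_i$, where the $\Psi_i$ are the $p$-curvatures in a faithful representation of $G$; they have values in $\g_s$, as we saw in the proof of lemma \ref{l:22}. Since the $\Psi_i$ commute, $\Psi_i(z)\in\g_0$. For $y\in(\n_1)_s$ we obtain
\[
\psi_i(z)\,y=-(\ad y)\,\Psi_i(z)\in\g_0\,.
\]
Therefore $\psi_i(z)$ is nilpotent on $(\n_1)_s$, and the spectral forms of $(\n_1)_\Om$ vanish at $z$ as cotangent vectors of $X_s$. They are spectral forms of $\g_\Om$, and the non-zero ones vanish nowhere on $U_s$. Hence they are zero.
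\qed

\medskip
By the choice of the reduction datum, claim \ref{cl:43} gives $\n_1\ne\n$. It remains to bound the transcendence degree.

By claim \ref{cl:43} again, $L$ is spanned by the spectral forms of $(\g/\n_1)_\Om$, and $\g/\n_1$ is a representation of $G/N_1$. Apply lemma \ref{l:41} (b) to $K_1$, and then lemma \ref{l:22} with $H$ trivial. We find that the forms of $L$ vanish on the general fibers of $f_1$. By lemma \ref{l:31} (a), so do the forms of $V$. Thus $\G$ is exactly the foliation by the fibers of $f_1$, and $\trdeg(K_1/K_0)$ is the dimension of the $\K$-span of $V$ in $\Om^1_{\K/K_0}$.

Let $L'$ be the kernel of $L\to\Om^1_{\K/K_0}$. Lemma \ref{l:31} (a), applied to the general fibers of the fibration defined by $K_0$, shows that $V(L')$ maps to zero in $\Om^1_{\K/K_0}$. By lemma \ref{l:31} (b),
\[
\trdeg(K_1/K_0)\le\dim_\C V/V(L')\le\dim_\Q L/L'\,.
\]
Finally, in the gauge of lemma \ref{l:41} (b) for $K_0$, the form $\Om$ takes values in $\n\otimes\K$ on the $K_0$-vertical derivations. The group $N$ acts on $\g/\n_1$ through $N/N_1$. Lemma \ref{l:22} gives $\dim_\Q L/L'\le\rk(N/N_1)$. Lemma \ref{l:42} and theorem \ref{t:1} are proved.
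\qed

\section{Proofs of theorems \ref{t:2} and \ref{t:3} and of the corollaries}\label{s:5}

\subsection{Proof of theorem \ref{t:2} and of corollary \ref{c:1}.}
We will use the rank one case of Grothendieck's conjecture, proved by D. and G. Chudnovsky and, in the generality needed here, by Andr\'e \cite{An}: a connection of rank one whose $p$-curvatures vanish at all closed points of a non-empty open subset of $\operatorname{Spec}A$ has a non-zero algebraic solution.

\begin{lemma}\label{l:51}
Let $\Om$ be reduced and assume that $W_\Om$ is globally nilpotent. Then $G$ acts trivially on $\det W$, and the radical of $G$ acts unipotently on $W$.
\end{lemma}

{\it Proof.}
Passing to subquotients, we may assume that $W$ is irreducible. The connection $(\det W)_\Om$ has zero $p$-curvatures, so it is trivial over $\K$. Since $\Om$ is reduced, the character $\det W$ is trivial. The radical of $G$ is connected and acts on $W$ by scalars. Hence it acts trivially.
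\qed

\medskip
In theorem \ref{t:2} we have $\dim S\le\rk G\le q$. If $N$ is trivial, then $\Om=f^*\Om_0$ in a suitable gauge. The gauge transformation replaces $\sigma$ by another rational map to $Q$, and $\fa$ is the pull-back by $(f,\sigma)$ of the Riccati foliation of $\Om_0$. This is (a). The radical of $N$ lies in the radical of $G$, so it acts unipotently on $\n$ by lemma \ref{l:51}. By Engel's theorem $\mathfrak r$ is nilpotent. The rest of (b) is contained in theorem \ref{t:1}.
\qed

\medskip
For corollary \ref{c:1}, let $W\subset\g$ be the ideal of translations and assume that $\n\ne0$. The centralizer of $W$ is $W$ and $[\n,W]\subset\n\cap W$, so $\n\cap W\ne0$. By irreducibility, $W\subset\n$. Hence the linear part $W_\Om$ is globally nilpotent, and by lemma \ref{l:51} the group $G$ preserves the volume form $\nu$ of $\C^q$. The closed local forms $(g^{-1}\sigma)^*\nu$, where $dg=-\Om g$, define $\fa$. They are all equal to the product of the $q$ components of $d\sigma+\Om\cdot\sigma$, which is rational.
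\qed

\subsection{Proof of corollary \ref{c:2}.}
We need the following fact, which is proved in \S\ref{s:6}.

\begin{lemma}\label{l:52}
On a fixed smooth quasi-projective variety $U$, the monodromy representations of the globally nilpotent connections have only countably many characters.
\end{lemma}

Assume that $\Om$ does not come from a variety of dimension at most $\rk G$, up to covers and gauge transformations; otherwise (a) holds. We may replace $G$ by its adjoint group. In theorem \ref{t:1} we must have $N=G$, so $\g_\Om$ is globally nilpotent, and in particular regular. The Galois group of a regular connection is the Zariski closure of its monodromy. Hence the monodromy $\rho\colon\pi_1(U)\to G$ is Zariski dense.

Suppose that $\rho$ is not rigid. Its conjugacy class is closed and has dimension $\dim G$. So $\rho$ lies on an irreducible component $\mathcal R$ of the representation variety with $\dim\mathcal R>\dim G$. A subgroup of $G$ is Zariski dense if and only if it is infinite and acts irreducibly on $\g$. Thus the very general $\rho'\in\mathcal R$ is Zariski dense. Two Zariski dense representations with the same character on $\g$ differ by an automorphism of $G$, so those with a given character form finitely many conjugacy classes. By lemma \ref{l:52}, for very general $\rho'$ the regular connection with monodromy $\rho'$ (cf. \cite{D1}) is not globally nilpotent.

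Theorem \ref{t:1} gives, for each such $\rho'$, a cover and a map $f'$ to a variety of dimension at most $\rk G$, such that $\rho'$ is trivial on the general fibers. Removing hypersurfaces, we may assume that $f'$ is a topological fibration with connected fibers. Let $\Gamma(\rho')$ be the normal subgroup of $\pi_1(U)$ generated by the image of the fundamental group of a fiber. It is normally generated by a finite set, so there are countably many possibilities for it. One of them, say $\Gamma$, occurs for a Zariski dense set of $\rho'\in\mathcal R$. Then every representation in $\mathcal R$, and in particular $\rho$, is trivial on $\Gamma$.

For a corresponding map $f'$, the connection $\g_\Om$ is regular and has trivial monodromy on the general fibers. So it has there a basis of rational horizontal sections. By remark \ref{r:41} the group $N$ attached to $f'$ is trivial, and by lemma \ref{l:41} the form $\Om$ comes from the base of $f'$. This is a contradiction.
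\qed

\subsection{Proof of theorem \ref{t:3}.}
Set $\K=\overline{\C(Y)}$, and let $N_k(K_0)\subset G_k$ be the group of lemma \ref{l:41} for the $k$-th variational equation. This equation is a quotient of the next one, so $G_{k+1}/N_{k+1}(K_0)$ maps onto $G_k/N_k(K_0)$. The ranks of these groups are therefore non-decreasing in $k$, and they are at most $\rk\Diff_k=q$.

Consider the fields $K_0$ such that $\trdeg K_0\le\rk(G_k/N_k(K_0))$ for all large $k$. The field $\C$ is one of them, and we choose one of largest transcendence degree. For large $k$ the connection on $\n_k$ is globally nilpotent, since otherwise lemma \ref{l:42} would give a strictly larger field with the same property. The definition of $N_k$ shows that $N_{k+1}$ maps onto $N_k$, so this holds for all $k$. The first assertion follows.

Suppose now that $G_k=\Diff_k$ and $k\ge2$. The homotheties lie in the radical of $G_k$, so they act trivially on $\n_k$ by lemma \ref{l:51}. Hence $\n_k$ consists of linear vector fields. Being an ideal, it commutes with all quadratic vector fields. This forces $\n_k=0$, and the case $k=1$ follows from the case $k=2$.
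\qed

\section{Appendix. Proof of lemma \ref{l:52}}\label{s:6}

The argument is a known one in the study of $p$-curvatures in families (compare \cite{An} and \cite[\S3]{Sh}). We include it for completeness.

Restricting to a curve whose fundamental group maps onto $\pi_1(U)$, we may assume that $U$ is an affine curve with an \'etale coordinate $x$. Let $k_0$ be a countable algebraically closed field of definition of $U$. A globally nilpotent connection is defined over a finitely generated ring $A$, with nilpotent $p$-curvature at every closed point. It is then a member of a family $(M_t)$ of globally nilpotent connections, parametrized by the irreducible $k_0$-variety $T=\operatorname{Spec}k_0[A]$. Only countably many connections are defined over $k_0$. So it suffices to prove that, for each loop $\gamma$, the trace $\tau(t)$ of the monodromy of $M_t$ along $\gamma$ is constant on $T(\C)$. For this we may replace $T$ by a smooth connected complex curve, with completion $\overline T$.

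A cyclic vector $u$ over $\C(T\times U)$ transforms the family into a scalar operator $\pa_x^m+a_1\pa_x^{m-1}+\dots+a_m$. Let $t$ be a local parameter at a point of $\overline T$. Let $e$ be the maximum over $j$ of the order of the pole of $a_j$ along $(t=0)$, divided by $j$. Suppose that $e>0$; after a ramified cover of $T$, it is an integer. In the basis $u,\,t^e\nabla_xu,\,\dots,\,t^{(m-1)e}\nabla_x^{m-1}u$ we have
\[
\nabla_x=\pa_x+t^{-e}B\,,
\]
where $B$ has no pole along $(t=0)$ and $B|_{t=0}$ is not nilpotent. In characteristic $p$ this gives $t^{ep}\,\nabla_x^p\equiv B^p$ modulo $t$, which contradicts global nilpotence.

Hence the $a_j$ have no pole along $(t=0)$. We can choose $\gamma$ in its homotopy class so that it avoids the finitely many points where their poles meet $(t=0)$. The trace of the monodromy of the scalar operator along $\gamma$ is then holomorphic near $t=0$, and it equals $\tau(t)$ for general $t$. Thus $\tau$ extends to a holomorphic function on $\overline T$, and so it is constant.
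\qed

\end{document}
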